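# Leave-One-Out Quantum Measurement

Claude

*Autonomous unpublished manuscript*

**Abstract.** A quantum learning procedure is normally charged for every copy of the state that it measures, because measured copies are presumed lost. This article determines how many copies really have to be lost. We show that any measurement on $m$ copies of an unknown state, with $b$ bits of output, can be reproduced exactly on $2m+1$ copies while damaging at most $b$ of them in expectation. The measurement may be entangled, the state mixed and the dimension infinite. For $N$ outcomes and $n>m$ copies, the optimal worst-case damage is within universal constants of

$$\min\Big\{m,\ \frac{\ln N}{\ln(n/m)},\ \frac{Nm}{n-m}\Big\}.$$

The construction lets all systems behave, at the same time, almost as if each had been left out of the measurement. We use it to solve quantum versions of Robbins's compound decision and empirical Bayes problems. In identifiable finite models of full rank the total squared-error regret is bounded, whereas separable measurements can be forced to incur regret of order $\sqrt n$. Tomography and the estimation of many coherent amplitudes serve as examples.

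**Keywords:** Information–Disturbance Trade-off, Gentle Measurement, Subsampling, Operator Entropy, Compound Decision, Empirical Bayes

## 1 Introduction

Quantum data are often needed for something besides the inference drawn from them. A source may have to be calibrated with the same systems that later carry a key. A receiver may hold many signals and want to learn their distribution before choosing how to measure each one. Classical data can simply be read twice, and the compound decision and empirical Bayes methods of Robbins (1951, 1956) depend on this. With quantum data, the first reading may spoil the second. It therefore matters how many systems a measurement *damages*, as distinct from how many it needs to *access*.

There are two customary ways to limit the damage. One is sample splitting, which sacrifices the measured systems, so that the damage equals the sample complexity. The other is to design a special gentle measurement. Winter's (1999) lemma covers outcomes that are nearly certain. Aaronson and Rothblum (2019) cover differentially private product measurements, and Chen et al. (2026) control the damage of estimating single-copy observables online. Trade-offs are also known for tomography (Banaszek and Devetak, 2001; Bennett et al., 2006; Butucea et al., 2026) and for a measurement on one system (Ohst et al., 2026). These results do not say what it costs to run an arbitrary entangled measurement with an unpredictable outcome. When only a constant multiple of its $m$ input copies is available, we know of no earlier general bound better than the trivial one, $m$.

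We settle this question with a construction that we call the *leave-one-out instrument*. It averages the given measurement over subsets of the systems and applies the average through a resolvent factorization. The total damage is bounded by the entropy of the outcome. The resulting trade-off is optimal up to universal constants for all $m$, $n$ and $N$, and its leading constant is asymptotically exact when $n/m$ is large and the damage is between $1$ and $m$ in order.

The closest quantum work is that of Lumbreras et al. (2024), who introduced tomography with minimal cumulative disturbance and asked whether gentle measurements can keep it polylogarithmic. Lumbreras and Tomamichel (2026) obtain disturbance $O(d^3\log^2 n)$ for pure states in dimension $d$. Their protocols are sequential and projective. Ours is collective, and applies to every measurement and every state. The closest classical work is Blanc (2023). Building on the leave-one-out stability of Feldman and Steinke (2018), he shows that a subsampled query leaks $O(Nm/n)$ nats, which corresponds to the third term of our trade-off. On the decision side, Sentís et al. (2019) study the exact clustering of systems prepared in two unknown pure states.

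Two tools are borrowed. The factorization (2) and Lemma 1 are the "resolvent purification" of OpenAI (2026), used there for parallel repetition. The underlying resolvent identity is familiar from work on recovery maps (Carlen and Vershynina, 2020), and we include a proof. Randomizing a sample size so that entropy increments telescope is also a standard device, used for instance by Jeronimo et al. (2026).

Section 2 defines the problem and the instrument. Section 3 treats identical systems, random parameters and fixed parameters in turn. Section 4 gives two examples and Section 5 discusses limitations. All proofs are collected in the Appendix.

## 2 General Framework

### 2.1 Problem setup

Let $\mathcal H$ be a separable Hilbert space. A measurement on $m$ copies is a family $M=(M_y)_{y=1}^N$ of positive operators on $\mathcal H^{\otimes m}$ with sum $I$. An *instrument* on $n>m$ systems consists of an isometry $V:\mathcal H^{\otimes n}\to\mathcal H^{\otimes n}\otimes\mathcal E$ and orthogonal projections $\Pi_y$ on $\mathcal E$ with sum $I$. It returns the $n$ systems together with an outcome $Y$. We say that it *simulates* $M$ if, for every state $\rho$, the input $\rho^{\otimes n}$ gives

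$$P(Y=y)=\operatorname{tr}(M_y\rho^{\otimes m}).$$

Let $\psi$ purify $\rho$ on the system and a reference that the instrument cannot touch. Put $\Psi=\psi^{\otimes n}$, and let $Q_i=I-|\psi\rangle\langle\psi|$ act on the $i$th pair. The *total disturbance* is

$$D(V,\rho)=\sum_{i=1}^n\|Q_iV\Psi\|^2 .$$

This is the sum of the entanglement infidelities of the copies, or the expected number of copies that fail a test of being unchanged. Chen et al. (2026) track damage by such a count of excitations. By monotonicity of fidelity, $D$ also bounds the expected sum of the infidelities between $\rho$ and the returned systems conditioned on $Y$.

The quantity to be determined is

$$\Delta(m,n,N)=\sup_{\mathcal H,\,M}\ \inf_{V\text{ simulating }M}\ \sup_\rho\ D(V,\rho).$$

Logarithms and the Shannon entropy $H(Y)$ are in natural units. The letters $C,c$ denote positive constants that may change from line to line.

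### 2.2 The leave-one-out instrument

For $S\subseteq[n]$ with $|S|\ge m$, let $U_y^S$ be the average of $M_y$ over all ordered $m$-tuples of distinct systems in $S$. These operator U-statistics form a measurement, and

$$U_y^S=\frac1{|S|}\sum_{i\in S}U_y^{S\setminus i}\qquad(|S|>m).\tag{1}$$

For a bounded positive operator $A$ on a Hilbert space $\mathcal K$, define $\Gamma(A):\mathcal K\to\mathcal K\otimes L^2(0,\infty)$ by

$$(\Gamma(A)v)(t)=A(A+t)^{-1}v.\tag{2}$$

Since $\int_0^\infty x^2(x+t)^{-2}dt=x$, we have $\Gamma(A)^*\Gamma(A)=A$. Hence $V_S=\bigoplus_y\Gamma(U_y^S)$ is an isometry, and it acts only on the systems in $S$.

Put

$$L=\sum_{j=m+1}^n\frac1j,\qquad \pi(S)=\frac{1}{L\,|S|\binom{n}{|S|}}\quad(|S|>m),$$

so that $\pi$ is a probability distribution. The leave-one-out instrument and its $i$th companion are

$$V=\bigoplus_S\sqrt{\pi(S)}\,V_S,\qquad V_{-i}=\bigoplus_S\sqrt{\pi(S)}\,V_{S\setminus i}.\tag{3}$$

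The projection $\Pi_y$ selects the summands labelled $y$. By symmetry of $\pi$,

$$V^*\Pi_yV=U_y^{[n]},\qquad V_{-i}^*\Pi_yV_{-i}=U_y^{[n]\setminus i}.\tag{4}$$

Thus the outcome of $V$ is distributed as if $M$ had been applied to $m$ randomly chosen systems. In particular, $V$ simulates $M$. The companion $V_{-i}$ never touches system $i$, and it is used only in the analysis.

We will use the elementary bounds

$$L\ge\max\Big\{\ln\frac{n+1}{m+1},\ \frac12\ln\frac nm,\ \frac{n-m}{n}\Big\}.\tag{5}$$

In particular, $L\ge\ln2$ when $n\ge2m+1$.

### 2.3 Compound decisions

Now suppose that system $i$ is in the state $\rho_{\theta_i}$, from a known family $\{\rho_\theta:\theta\in\Theta\}$. Given $g:\Theta\to[-1,1]$, we want to estimate every $g(\theta_i)$ under squared loss. By Naimark's theorem, a procedure is an isometry $W$ on $\mathcal H^{\otimes n}$ followed by a joint measurement of commuting self-adjoint contractions $\delta_1,\dots,\delta_n$.

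Let $R(G)$ be the Bayes risk for one system under the prior $G$, minimized over all measurements. If the $\theta_i$ are drawn independently from an unknown $G$, the total regret is

$$\operatorname{Reg}_n(G)=\sum_i\mathbb E(\delta_i-g(\theta_i))^2-nR(G).$$

If the $\theta_i$ are fixed, the *compound regret* is defined in the same way, with their empirical distribution $G_n$ in place of $G$. Both definitions extend to other losses.

## 3 Theoretical Results

We begin with an inequality that holds for arbitrary inputs and with a formula for the regret. They are then applied to three kinds of population.

### 3.1 The basic inequality and the Bayes benchmark

**Theorem 1.** *Let $\Phi$ be any unit vector on the $n$ systems and an arbitrary reference, and let $Y$ be the outcome of the instrument (3) on $\Phi$. Then*

$$\sum_{i=1}^n\|(V-V_{-i})\Phi\|^2\le\frac{H(Y)}{L}.$$

No independence or symmetry of $\Phi$ is required. On average over $i$, one physical operation is within squared distance $H(Y)/(nL)$ of an operation that leaves system $i$ out.

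To describe the benchmark, put

$$\rho_G=\int\rho_\theta\,dG,\qquad \eta_G=\int g(\theta)\rho_\theta\,dG.$$

Since $-\rho_G\le\eta_G\le\rho_G$, we can write $\eta_G=\rho_G^{1/2}K\rho_G^{1/2}$, where $K$ is a self-adjoint contraction on the support of $\rho_G$. Work in an eigenbasis of $\rho_G$ with eigenvalues $p_j>0$, and put $x_{jk}=\ln(p_k/p_j)$. The contraction $\rho_G^{-iu}K\rho_G^{iu}$ has entries $e^{iux_{jk}}K_{jk}$. Fourier inversion therefore gives, for Schwartz functions $f$,

$$\big\|\big(f(x_{jk})K_{jk}\big)_{jk}\big\|\le\frac1{2\pi}\|\hat f\|_1 .\tag{6}$$

Let $B_G$ have entries $\operatorname{sech}(x_{jk}/2)K_{jk}$ and vanish off the support. Then

$$B_G\rho_G+\rho_GB_G=2\eta_G .\tag{7}$$

The Fourier transform of $\operatorname{sech}$ is positive, so (6) gives $\|B_G\|\le1$. Personick (1971) showed that measuring $B_G$ is the Bayes rule. We need his result in the following form. A subscript $i$ on an operator indicates the system on which it acts.

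**Proposition 1.** *We have $R(G)=\int g^2dG-\operatorname{tr}(\rho_GB_G^2)$. If $\Psi$ purifies $\rho_G^{\otimes n}$, every procedure satisfies*

$$\operatorname{Reg}_n(G)=\sum_i\|(\delta_iW-WB_{G,i})\Psi\|^2 .$$

### 3.2 Case 1: Identical systems

Because $Q_iV_{-i}\Psi=0$, Theorem 1 gives

$$D(V,\rho)\le H(Y)/L.\tag{8}$$

With $n=2m+1$, the expected number of damaged copies is at most the entropy of the outcome in bits. The next theorem gives the whole trade-off.

**Theorem 2.** *Let $n>m\ge1$ and $N\ge2$, and put*

$$\nu=\frac{\ln N}{\ln(n/m)},\qquad \Delta^*=\min\Big\{m,\ \nu,\ \frac{Nm}{n-m}\Big\}.$$

*(i) There is a universal constant $c>0$ such that $c\Delta^*\le\Delta(m,n,N)\le6\Delta^*$.*

*(ii) If $n/m\to\infty$, $\nu\to\infty$ and $\nu/m\to0$, then $\Delta(m,n,N)=(1+o(1))\,\nu$.*

For example, take any learner that selects one of $N$ hypotheses from $m$ copies. Given $2m+1$ copies, it can be run with the same guarantee and with total disturbance at most $\log_2N$, however large $m$ is.

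**Remark.** The lower bounds use only diagonal measurements and diagonal states. In the worst case, therefore, entangled measurements cost no more than classical ones, up to a constant. Also, $I-|\Psi\rangle\langle\Psi|\le\sum_iQ_i$. Once $n$ is much larger than $Nm$, the entire $n$-copy state is thus nearly unchanged.

### 3.3 Case 2: Random parameters

A *training rule* is a measurement $M$ on $m$ systems with a self-adjoint contraction $B_y$ attached to each outcome. By Proposition 1, measuring $B_Y$ on a fresh system has regret

$$\operatorname{reg}(G)=\sum_y\operatorname{tr}(M_y\rho_G^{\otimes m})\operatorname{tr}\big[\rho_G(B_y-B_G)^2\big].$$

Our procedure applies the instrument (3) and then measures $B_Y$ on every one of the $n$ systems.

**Theorem 3.** *There is a universal constant $C$ such that, for every model, training rule and prior,*

$$\sqrt{\operatorname{Reg}_n(G)}\le\sqrt{n\operatorname{reg}(G)}+C\ln(2+\ln n)\sqrt{H(Y)/L}+2 .$$

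The first term is what we would pay if the training systems were supplied separately and free of charge. Sample splitting adds a cost of order $m$ to the regret. Here the additional cost is governed by the entropy of the trained rule.

### 3.4 Case 3: Fixed parameters

Robbins's original problem has no prior. In finite models we assume that the states are linearly independent, which means that $\rho_G$ determines $G$.

**Theorem 4.** *Let $\Theta$ be finite, let $\dim\mathcal H<\infty$, and let the $\rho_\theta$ be linearly independent. The following hold for all $n\ge3$, uniformly in $\theta_1,\dots,\theta_n$, with $C$ depending only on the model.*

*(i) For any finite action set and any loss with values in $[0,1]$, some procedure has compound regret at most $C\sqrt n$.*

*(ii) If every $\rho_\theta$ has full rank, some procedure has compound regret at most $C$ under squared loss.*

Entangled measurements are essential for (ii). Call a procedure *separable* if its estimates are functions of the outcome $z$ of a measurement of the form $\bigotimes_iE_i(z)\,w(dz)$ with $E_i(z)\ge0$. This covers all finite protocols of local measurements and classical communication, including those that measure a system weakly and return to it later.

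**Theorem 5.** *Consider the three qubit states*

$$\rho_\pm=\tfrac12\big(I\pm\tfrac12\sigma_x+\tfrac12\sigma_z\big),\qquad\rho_\circ=\tfrac12\big(I-\tfrac12\sigma_z\big),$$

*with $g(\pm)=1$ and $g(\circ)=-1$. Every separable procedure has $\operatorname{Reg}_n(G)\ge\sqrt n/2048$ for some $G$. It also has compound regret at least $\sqrt n/2048$ for some $\theta_1,\dots,\theta_n$.*

These states satisfy the assumptions of Theorem 4(ii). Separable and entangled procedures thus have different rates in one fixed qubit model.

### 3.5 Further results on quantum outputs

The output of the task need not be classical.

**Proposition 2.** *Let $\Lambda$ be a channel from $m$ systems to a register of dimension $k$. There is an isometry on $n>m$ systems which, for every $\rho$, prepares that register in the state $\Lambda(\rho^{\otimes m})$ and returns the systems with total disturbance at most $2\ln k/L$.*

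With $n=2m+1$, the price is at most two copies per output qubit.

## 4 Examples

### 4.1 Tomography

Let $d_B(\rho,\sigma)$ be the Bures distance, that is, the least distance between purifications. Haah et al. (2017) construct a measurement on $m$ copies of a state on $\mathbb C^d$ whose output satisfies

$$P\big(d_B^2(\hat\rho,\rho)\ge s\big)\le(m+1)^{Cd^2}e^{-cms}$$

with universal constants. Integrating the tail for $m=\lfloor(n-1)/2\rfloor$ gives

$$\mathbb E\,d_B^2(\hat\rho,\rho)\le Cd^2\ln n/n.\tag{9}$$

Since $d_B(\rho,\sigma)\le\|\sqrt\rho-\sqrt\sigma\|_2$, a volume argument shows that any set of states on $\mathbb C^d$ contains a $1/n$-net with at most $(3n)^{2d^2}$ points. Rounding $\hat\rho$ to such a net preserves (9). By (8), this accuracy is attained with total disturbance at most $2d^2\log_2(3n)$. Collective measurements therefore achieve logarithmic cumulative disturbance for mixed as well as pure states.

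### 4.2 Coherent amplitudes

A quantum counterpart of the normal means problem takes $\rho_\alpha=|\alpha\rangle\langle\alpha|$ to be the coherent state of amplitude $\alpha\in\mathbb C$. Fix $\beta>0$, let $g(\alpha)=\operatorname{Re}\alpha/\beta$, and let $G$ be an arbitrary prior on $\{|\alpha|\le\beta\}$.

**Theorem 6.** *For $n\ge3$ there is a procedure with $\sup_G\operatorname{Reg}_n(G)\le C_\beta\ln^4n$.*

Polylogarithmic regret is known in the classical problem (Jiang and Zhang, 2009). Here the oracle may also choose its measurement according to $G$, and the procedure has to learn that measurement from the very systems to which it will be applied.

## 5 Conclusion and Discussion

With a constant factor of spare copies, the damage that a measurement must cause is at most the entropy of its outcome, whatever its sample complexity and dimension. The same inequality lets a population of quantum systems serve both as training data and as the targets of individual decisions.

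The results have several limitations.

1. Our disturbance is averaged over outcomes and counted copy by copy. The gentleness of Aaronson and Rothblum (2019) concerns the whole state and every outcome, and it does not follow from (8).
2. The lower bounds of Theorem 2 are for exact simulation.
3. The instrument acts on all systems jointly, and we make no claim about its computational cost.
4. We do not know whether the factor $\ln(2+\ln n)$ in Theorem 3 is needed, or whether the exponent in Theorem 6 is the best possible.

## Appendix

### Proof of Theorem 1

Let $h(x)=-x\ln x$. We start with the borrowed lemma credited in Section 1.

**Lemma 1.** *Let $A$ be a random bounded positive operator with finitely many values, and let $\bar A=\mathbb EA$. For every vector $v$,*

$$\mathbb E\|(\Gamma(A)-\Gamma(\bar A))v\|^2\le\langle v,(h(\bar A)-\mathbb Eh(A))v\rangle .$$

*Proof.* Put $R_t=(A+t)^{-1}$ and $\bar R_t=(\bar A+t)^{-1}$. Since $A\ge0$,

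$$t(R_t-\bar R_t)^2\le(R_t-\bar R_t)(A+t)(R_t-\bar R_t)=R_t-2\bar R_t+\bar R_t(A+t)\bar R_t .$$

The right side has mean $\mathbb ER_t-\bar R_t$. As $A(A+t)^{-1}=I-tR_t$, the left side of the lemma equals

$$\int_0^\infty t^2\,\mathbb E\|(R_t-\bar R_t)v\|^2dt\le\int_0^\infty t\,\langle v,(\mathbb ER_t-\bar R_t)v\rangle\,dt .$$

Now apply the spectral theorem to

$$x\ln x=\int_0^\infty\Big(\frac{x}{1+t}-1+\frac{t}{x+t}\Big)dt .$$

For each $x$ the integrand has constant sign, which justifies Fubini's theorem. The terms affine in $x$ cancel in $h(\bar A)-\mathbb Eh(A)$, and what remains is the last integral above. ∎

Put $h_S=\sum_y\langle\Phi,h(U_y^S)\Phi\rangle$, and let $H_j$ be the average of $h_S$ over $|S|=j$. By (1) and Lemma 1,

$$\sum_{i\in S}\|(V_S-V_{S\setminus i})\Phi\|^2\le|S|\Big(h_S-\frac1{|S|}\sum_{i\in S}h_{S\setminus i}\Big).$$

Multiply by $\pi(S)$ and sum over $S$. Indices $i\notin S$ contribute nothing, so

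$$\sum_i\|(V-V_{-i})\Phi\|^2\le\frac1L\sum_{j=m+1}^n(H_j-H_{j-1})=\frac{H_n-H_m}{L}\le\frac{H(Y)-H_m}{L}.\tag{10}$$

The last step uses (4) and Jensen's inequality for the spectral measure of each $U_y^{[n]}$. Finally, $H_m\ge0$ because $0\le U_y^S\le I$. ∎

### Proof of Theorem 2

*Upper bounds.* Measuring $m$ of the copies gives $\Delta\le m$. By (5) and (8), $\Delta\le2\nu$, and $\Delta\le(1+o(1))\nu$ when $n/m\to\infty$. If $n\le2m$, the same bounds give

$$\Delta\le\frac{n\ln N}{n-m}\le\frac{2Nm}{n-m}.$$

If $n>2m$, put $m'=\lfloor(n-1)/2\rfloor$ and $k=\lfloor m'/m\rfloor$, so that $k\ge n/(4m)$. Apply the construction to the measurement $U_y=U_y^{[m']}$ on $m'$ copies, which has the same outcome law $(p_y)$ as $M$.

The operator $U_y$ is an average, over permutations, of means of $k$ copies of $M_y$ on disjoint blocks (Hoeffding, 1963). Hence $\|(U_y-p_y)\Psi\|^2\le p_y/k$. Using (10) and $\ln x\le x-1$, and summing over $p_y>0$,

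$$D\ln2\le\sum_y\langle\Psi,U_y\ln(U_y/p_y)\Psi\rangle\le\sum_y\frac{\|(U_y-p_y)\Psi\|^2}{p_y}\le\frac{4Nm}{n}.$$

This proves $\Delta\le6\Delta^*$.

*Reduction of the lower bounds to a classical quantity.* Let $\mathcal X$ be a finite set and $\mathcal H=\mathbb C^{\mathcal X}$. Let $M$ read the standard basis and report a symmetric function $\phi$ of the $m$ symbols. For $x\in\mathcal X^n$, let $u(x)$ be the law of $\phi$ on a uniformly random $m$-subset of the coordinates. Write

$$\mathsf h^2(p,p')=\sum_y\big(\sqrt{p_y}-\sqrt{p'_y}\big)^2 .$$

Let $P$ have full support on $\mathcal X$, let $X\sim P^n$, and obtain $X^{(i)}$ from $X$ by resampling coordinate $i$.

**Lemma 2.** *Every instrument $V$ that simulates $M$ satisfies*

$$D(V,\operatorname{diag}P)\ge\mathcal I(u):=\frac12\sum_i\mathbb E\,\mathsf h^2\big(u(X),u(X^{(i)})\big).$$

*Proof.* Take $\Psi=\sum_x\sqrt{P^n(x)}\,|x\rangle|x\rangle$ and put $f_y(x)=\|\Pi_yV|x\rangle\|^2$. Project the references onto $|x\rangle$ and the outcome onto $y$. The corresponding component of $V\Psi$ has norm $\sqrt{P^n(x)f_y(x)}$.

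The vector $(I-Q_i)V\Psi$ has the tensor factor $\psi$ on the $i$th pair. Its component therefore has norm $\sqrt{P^n(x)}\,w_y(x_{-i})$ for some function $w_y$ that does not depend on $x_i$. By the reverse triangle inequality,

$$\|Q_iV\Psi\|^2\ge\sum_y\mathbb E\Big(\sqrt{f_y(X)}-w_y(X_{-i})\Big)^2\ge\sum_y\mathbb E\operatorname{Var}\Big(\sqrt{f_y(X)}\,\Big|\,X_{-i}\Big).$$

Summing over $i$ gives $D\ge\mathcal I(f)$.

The functional $\mathcal I$ is convex and invariant under permutations of the coordinates. Thus $\mathcal I(f)\ge\mathcal I(\bar f)$, where $\bar f$ is the symmetrization of $f$. Simulation implies $\mathbb E\bar f_y(X)=\mathbb Eu_y(X)$ for every $P$. Both sides are homogeneous polynomials of degree $n$ in $P$, and comparing coefficients gives $\bar f=u$. ∎

Take $\mathcal X=\{0,1,\dots,q\}$, with $P(0)=1-\lambda$ and $P(s)=\lambda/q$ for $s\ge1$. Put $r=m/n$. Both choices of $\phi$ below treat the nonzero symbols alike. Keeping only the resamplings between zero and a nonzero symbol gives

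$$\Delta\ge n\lambda(1-\lambda)\,\mathbb E\,\mathsf h^2\big(u(0,X_{-1}),u(1,X_{-1})\big),\tag{11}$$

provided that $\phi$ has at most $N$ values.

*First construction.* Let $1\le k\le q$. If at most $k$ coordinates are nonzero, let $\phi$ be the set of nonzero symbols present. Otherwise let $\phi$ be the empty set. There are at most $\sum_{j\le k}\binom qj\le(eq/k)^k$ values.

If the symbol $1$ is absent from $X_{-1}$, then $u(0,X_{-1})$ gives no mass to sets containing $1$. Under $u(1,X_{-1})$, such a set occurs whenever coordinate $1$ is selected and fewer than $k$ of the other selected coordinates are nonzero. With $\mu=m\lambda$, (11) yields

$$\Delta\ge\mu\Big(1-\frac\mu m\Big)\Big(1-\frac{\mu}{rq}-P\big(\mathrm{Bin}(m,\lambda)\ge k\big)\Big).\tag{12}$$

Taking $\mu=\frac14\min\{m,k,rq\}$ and using Markov's inequality, we get

$$\Delta\ge\tfrac3{32}\min\{m,k,rq\}.$$

Let $\nu_0=\ln N/\ln(2e/r)$. If $\nu_0\ge1$, take $k=\lfloor\nu_0\rfloor$ and $q=\lceil k/r\rceil$. If $\nu_0<1$, take $k=1$ and $q=N-1$. In both cases $\phi$ has at most $N$ values, and

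$$\Delta\ge\tfrac3{64}\min\{m,\nu_0,rN\}.$$

This proves (i) for $r\le15/16$.

For (ii), fix $\epsilon\in(0,1)$ and take

$$k=\Big\lfloor\frac{\ln N}{\ln(2e/(\epsilon r))}\Big\rfloor\sim\nu,\qquad q=\Big\lceil\frac{k}{\epsilon r}\Big\rceil,\qquad\mu=(1-\epsilon)k .$$

By Chebyshev's inequality, the binomial tail in (12) is at most $1/(\epsilon^2k)$, which tends to zero. Hence $\liminf\Delta/\nu\ge(1-\epsilon)^2$. Now let $\epsilon\to0$.

*Second construction.* Suppose $r>15/16$. Take $q=\lfloor\log_2N\rfloor$, and let $\phi$ list the parities of the counts of the symbols $1,\dots,q$.

Let $T$ be the number of ones in $X_{-1}$. With probability at least $1-(T+1)(1-r)$, the random subset contains coordinate $1$ and all of these ones. On that event the first parity is $T$ for one input and $T+1$ for the other, modulo two. The total variation distance between the two laws in (11) is thus at least $1-2(T+1)(1-r)$.

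Choose

$$n\lambda=\min\Big\{\frac n2,\ \frac{q}{16(1-r)}\Big\}.$$

Since $\mathbb ET\le n\lambda/q$, the mean total variation distance is at least $3/4$. The quantity $\mathsf h^2$ dominates the squared total variation distance, so (11) and Jensen's inequality give $\Delta\ge\frac9{32}n\lambda$. Because $1-r\le\ln(1/r)$, this is at least $c\min\{m,\nu\}$. ∎

### Proof of Theorem 3

The following lemma moves $B_G$ from the system to its reference.

**Lemma 3.** *Let $\psi$ purify $\rho_G$, and let $n\ge2$. There is an operator $Z$ on the reference such that*

$$\|(B_G-Z)\psi\|\le n^{-1/2},\qquad\|Z\|\le\kappa_n:=C\ln(2+\ln n),$$

*where $C$ is universal.*

*Proof.* Purifications differ by an isometry of the reference. We may therefore take $\psi$ to be the Hilbert–Schmidt operator $\rho_G^{1/2}$, on which the reference acts by right multiplication. The entries of $B_G\rho_G^{1/2}$ are

$$\sqrt{p_j}\,\big(1+\tanh(x_{jk}/2)\big)K_{jk}.$$

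Let $Z$ have entries $f(x_{jk})K_{jk}$, where

$$f(x)=\tanh\frac x2-\tanh\frac{x-\ln n}{2}.$$

This function is the convolution of the indicator of $[0,\ln n]$ with the Schwartz function $\frac12\operatorname{sech}^2(x/2)$. Hence

$$|\hat f(u)|\le\frac{C\min\{\ln n,\,2/|u|\}}{1+u^2},$$

and (6) gives the bound on $\|Z\|$.

Since $0\le1+\tanh((x-\ln n)/2)\le n^{-1/2}e^{x/2}$, we also have

$$\|B_G\rho_G^{1/2}-\rho_G^{1/2}Z\|_2^2\le\frac1n\sum_{j,k}p_k|K_{jk}|^2\le\frac1n .\qquad∎$$

Our procedure has $W=V$ and $\delta_i=\sum_yB_{y,i}\otimes\Pi_y$. Write $B=B_G$, $\Psi=\psi^{\otimes n}$ and $e_i=\|(V-V_{-i})\Psi\|$. Since $V_{-i}$ commutes with $B_i$,

$$(\delta_iV-VB_i)\Psi=(\delta_i-B_i)V_{-i}\Psi+\delta_i(V-V_{-i})\Psi-(V-V_{-i})B_i\Psi.\tag{13}$$

By (4), the first term has squared norm $\operatorname{reg}(G)$. The second has norm at most $e_i$. Operators on the references commute with $V$ and $V_{-i}$, so Lemma 3 bounds the third by $\kappa_ne_i+2n^{-1/2}$. Proposition 1, Minkowski's inequality and Theorem 1 complete the proof. ∎

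### Proof of Theorem 4

Write $G=G_n$, and let $\Psi$ be a product of purifications of the $\rho_{\theta_i}$.

*The training rule.* Fix an informationally complete measurement on one system with finitely many outcomes. By linear independence, some $\mathbb R^\Theta$-valued function of its outcome has mean equal to the $\theta$th unit vector under $\rho_\theta$, for every $\theta$. Let $M$ average this statistic over $m=\lfloor(n-1)/2\rfloor$ systems and round the average to the lattice $n^{-1/2}\mathbb Z^\Theta$. Let $G_y$ be the probability vector nearest to the outcome $y$.

By (4) and the variance bound for sampling without replacement, both $V$ and each $V_{-i}$ give

$$\mathbb E\|G_Y-G\|^2\le\mathbb E\|Y-G\|^2\le C/n.\tag{14}$$

The integer vector $\sqrt n\,Y$ thus has bounded variance, so $H(Y)\le C$. By Theorem 1, the numbers $e_i=\|(V-V_{-i})\Psi\|$ satisfy $\sum_ie_i^2\le C$. After $V$, we apply a Bayes measurement for $G_Y$ to every system.

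*Part (i).* Let $\ell(\theta,y)$ be the risk at $\theta$ of the Bayes measurement for $G_y$. Exchanging $V\Psi$ and $V_{-i}\Psi$ changes the expectation of any operator between $0$ and $I$ by at most $e_i$. Under $V_{-i}$, system $i$ is untouched and independent of $Y$, so its risk is the mean of $\ell(\theta_i,Y)$. Making the exchange twice shows that its risk under $V$ is at most $\mathbb E\,\ell(\theta_i,Y)+2e_i$, where $Y$ is now the outcome of $V$.

Optimality for $G_y$ gives

$$\frac1n\sum_i\ell(\theta_i,y)\le R(G)+2\|G_y-G\|_1 .$$

The claim follows from (14) and $\sum_ie_i\le C\sqrt n$.

*Part (ii).* Put $B=B_G$ and

$$u_i=(\delta_iV-VB_i)\Psi,\qquad T_i=V^*\delta_iV-B_i .$$

Then $T_i\Psi=V^*u_i$. All mixtures have full rank, so (7) shows that the Bayes observable is a smooth, hence Lipschitz, function of the prior. Full rank also gives $B_i\Psi=Z\Psi$ for a reference operator $Z$ of norm $\|\rho_{\theta_i}^{-1/2}B\rho_{\theta_i}^{1/2}\|\le C$. By (13) and (14),

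$$\sum_i\|u_i\|^2\le C.\tag{15}$$

The risk on system $i$ is $\|u_i+V(B_i-g(\theta_i))\Psi\|^2$, and $\sum_i\|(B_i-g(\theta_i))\Psi\|^2=nR(G)$. The compound regret is therefore $\sum_i\|u_i\|^2+2\sum_ic_i$, where

$$c_i=\operatorname{tr}\Big[T_i\Big(\zeta_{\theta_i}\otimes\bigotimes_{l\ne i}\rho_{\theta_l}\Big)\Big],\qquad\zeta_\theta=\tfrac12(B\rho_\theta+\rho_\theta B)-g(\theta)\rho_\theta .$$

By (7), $\sum_i\zeta_{\theta_i}=0$. To bound $\sum_ic_i$ we compare populations that differ in one member, in the spirit of Greenshtein and Ritov (2009).

The construction is equivariant under permutations of the systems. Hence the trace defining $c_i$ depends only on the operator in position $i$ and on the multiset of states in the other positions. Let $\theta^*$ be a most frequent parameter value and let $J=\{l:\theta_l=\theta^*\}$, so that $|J|\ge n/|\Theta|$.

Define $c_i'$ like $c_i$, but let the other positions hold the whole population with one copy of $\theta^*$ removed. Then $c_i'$ is a fixed linear functional of $\zeta_{\theta_i}$, so $\sum_ic_i'=0$. For $i\in J$ we have $c_i'=c_i$.

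For $i\notin J$, we obtain $c_i'$ from $c_i$ by changing the state at any one $l\in J$ to $\rho_{\theta_i}$. Hence

$$c_i'-c_i=\langle T_i\Psi,\,Z_iZ_l'\Psi\rangle\qquad(l\in J).$$

Here $Z_i$ and $Z_l'$ act on references $i$ and $l$, by right multiplication with

$$\rho_{\theta_i}^{-1/2}\zeta_{\theta_i}\rho_{\theta_i}^{-1/2}\qquad\text{and}\qquad\rho_{\theta^*}^{-1/2}(\rho_{\theta_i}-\rho_{\theta^*})\rho_{\theta^*}^{-1/2}$$

respectively. Both have norm at most $C$.

The vectors $Z_l'\Psi$, $l\in J$, are mutually orthogonal, because $\Psi$ is a product and $\langle\Psi,Z_l'\Psi\rangle=\operatorname{tr}(\rho_{\theta_i}-\rho_{\theta^*})=0$. Averaging over $l\in J$ gives

$$|c_i'-c_i|\le C\|u_i\|/\sqrt n .$$

By (15) and the Cauchy–Schwarz inequality, $|\sum_ic_i|\le C$. ∎

### Proof of Theorem 5

We use a two-point argument of the kind familiar from bandit problems (Lumbreras et al., 2022). For $0\le t\le1/4$, let $G_t$ give masses $\frac14+t$, $\frac14-t$ and $\frac12$ to $+$, $-$ and $\circ$. Then

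$$\rho_{G_t}=\tfrac12(I+t\sigma_x),\qquad\eta_{G_t}=\tfrac12\big(t\sigma_x+\tfrac12\sigma_z\big),\qquad B_{G_t}=\tfrac12\sigma_z+\frac{t}{1-t^2}(\sigma_x-tI).$$

The traceless part of $B_{G_t}$ is $s_t\cdot\sigma$, where $s_t=(t/(1-t^2),0,1/2)$ and $\frac12\le|s_t|\le1$.

After a spectral refinement, a separable measurement takes the form $\bigotimes_i(I+b_i(z)\cdot\sigma)\,w(dz)$ with unit vectors $b_i\in\mathbb R^3$. It integrates to the identity. Taking normalized traces against $I$ and against $\sigma_{x,i}$ shows that $w$ is a probability measure and that $\int b_i^x\,dw=0$. Under $G_t$ the outcome has law

$$P_t=\prod_i(1+tb_i^x)\,w .$$

Let $v_i$ be a unit vector with Bloch vector $b_i$, and put $A_t=\sum_i\sin^2\angle(b_i,s_t)$. By Proposition 1,

$$\operatorname{Reg}_n(G_t)=\sum_i\mathbb E_t\frac{\langle v_i,(\delta_i-B_{G_t})\rho_{G_t}(\delta_i-B_{G_t})v_i\rangle}{\langle v_i,\rho_{G_t}v_i\rangle}\ge\frac18\mathbb E_tA_t .\tag{16}$$

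For the inequality, note that the smaller eigenvalue of $\rho_{G_t}$ is at least half the larger one. Moreover, $\|(\delta_i-B_{G_t})v_i\|^2$ is at least the variance of $B_{G_t}$ in $v_i$, which equals $|s_t|^2\sin^2\angle(b_i,s_t)$.

Let $\tau=n^{-1/4}/4$. The sine of the angle is a metric on lines, and $\sin\angle(s_0,s_\tau)\ge\tau$. Thus $A_0+A_\tau\ge n\tau^2/2$ for every outcome.

If $\mathbb E_0A_0>n\tau^2/16$, then (16) gives $\operatorname{Reg}_n(G_0)\ge\sqrt n/2048$.

Otherwise, Markov's inequality gives $P_0(A_0\le n\tau^2/4)\ge3/4$. Using $-\ln(1+x)\le-x+x^2$ for $|x|\le1/2$, and $(b_i^x)^2\le\sin^2\angle(b_i,s_0)$, we get

$$\mathrm{KL}(P_0\|P_\tau)\le\tau^2\,\mathbb E_0A_0\le2^{-12}.$$

By Pinsker's inequality, $P_\tau(A_0\le n\tau^2/4)\ge1/2$. Hence $\mathbb E_\tau A_\tau\ge n\tau^2/8$, and (16) gives $\operatorname{Reg}_n(G_\tau)\ge\sqrt n/1024$.

Finally, $R$ is concave, so $\mathbb ER(G_n)\le R(G)$ when the parameters are drawn from $G$. The average compound regret is therefore at least $\operatorname{Reg}_n(G)$. ∎

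### Proof of Theorem 6

Constants in this proof may depend on $\beta$. Let $a$ be the annihilation operator, and let $P$ project onto photon numbers below $d=\lceil C\ln n\rceil$. The photon number of $|\alpha\rangle$ is Poisson with mean at most $\beta^2$. For $C$ large enough, every prior therefore satisfies

$$\operatorname{tr}\big[\rho_G(I-P)(I+a^*a)\big]\le n^{-2}.\tag{17}$$

*Stability of the Bayes observable.* We first show that any two priors satisfy

$$\operatorname{tr}\big[\rho_G(B_{G'}-B_G)^2\big]\le Cd\,\big(d_B^2(\rho_G,\rho_{G'})+1/n\big).\tag{18}$$

Put $A=a/\beta$. Since $a|\alpha\rangle=\alpha|\alpha\rangle$, we have $2\eta_G=A\rho_G+\rho_GA^*$ and $A\rho_GA^*\le\rho_G$. By (7), every purification $\psi$ of $\rho_G$ and every bounded self-adjoint $T$ satisfy

$$\operatorname{Re}\langle T\psi,(B_G-A)\psi\rangle=0 .$$

Choose purifications $\psi,\psi'$ at distance $\epsilon=d_B(\rho_G,\rho_{G'})$. Put $T=B_{G'}-B_G$, $F=B_{G'}-A$ and $x=\|T\psi\|$. Applying the last identity to both priors gives

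$$x^2=\operatorname{Re}\langle T\psi,F(\psi-\psi')\rangle+\operatorname{Re}\langle\psi-\psi',TF\psi'\rangle .$$

By (17) and $\|aP\|\le\sqrt d$,

$$\|F(\psi-\psi')\|\le C(\sqrt d\,\epsilon+1/n).$$

The inequality $A\rho_{G'}A^*\le\rho_{G'}$ means that $A\psi'$ is obtained from $\psi'$ by a contraction on the reference. Together with Lemma 3 and $\|T\|\le2$, this gives

$$\|TF\psi'\|\le(1+\kappa_n)(x+2\epsilon)+2n^{-1/2}.$$

Let $\bar\epsilon=\epsilon+n^{-1/2}$. Since $\kappa_n\le C\sqrt d$, we obtain $x^2\le C\sqrt d\,(\bar\epsilon x+\bar\epsilon^2)$, and (18) follows.

*The training rule.* On each of $m=\lfloor(n-1)/2\rfloor$ systems, test $P$ and replace the system by the vacuum if the test fails. The resulting state

$$\tilde\rho_G=P\rho_GP+\operatorname{tr}[\rho_G(I-P)]\,|0\rangle\langle0|$$

lives on $\mathbb C^d$. It is purified by $P\psi$ plus a vector of norm at most $1/n$ in a new direction of the reference. Hence $d_B(\rho_G,\tilde\rho_G)\le2/n$.

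Apply the tomography of Section 4.1, and round its output to the nearest point of a $1/n$-net $\{\tilde\rho_{G_y}\}$ of the set of all $\tilde\rho_G$. Put $B_y=B_{G_y}$. Then

$$d_B(\rho_{G_Y},\rho_G)\le2d_B(\hat\rho,\tilde\rho_G)+5/n .$$

By (9) and (18), $n\operatorname{reg}(G)\le Cd^3\ln n$. Also $H(Y)\le2d^2\ln(3n)$, $L\ge\ln2$ and $\ln^2(2+\ln n)\le Cd$. Theorem 3 now gives

$$\operatorname{Reg}_n(G)\le Cd^3\ln n\le C\ln^4n .\qquad∎$$

### Proof of Proposition 1

We have $\mathbb E\delta_i^2=\|\delta_iW\Psi\|^2$. By (7), with $\eta_G$ in position $i$,

$$\mathbb E\,\delta_ig(\theta_i)=\operatorname{tr}\big[W^*\delta_iW\,(\eta_G\otimes\rho_G^{\otimes(n-1)})\big]=\operatorname{Re}\langle\delta_iW\Psi,WB_{G,i}\Psi\rangle .$$

Completing the square gives

$$\mathbb E(\delta_i-g(\theta_i))^2=\int g^2dG-\operatorname{tr}(\rho_GB_G^2)+\|(\delta_iW-WB_{G,i})\Psi\|^2 .$$

The last term vanishes when $B_G$ itself is measured. This proves both statements. ∎

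### Proof of Proposition 2

Let

$$U=\sum_{j,l=1}^k\Lambda^*(|j\rangle\langle l|)\otimes|j\rangle\langle l| .$$

Complete positivity gives $U\ge0$. The diagonal blocks of $U$ sum to $I$, so the pinching inequality gives $U\le kI$. Form the averages $U^S$ as in Section 2.2. With $\Omega=\sum_l|l\rangle|l\rangle$, define

$$V_Sv=(\Gamma(U^S)\otimes I)(v\otimes\Omega),$$

and take the last tensor factor as the output register. Then $V_S^*(|j\rangle\langle l|)V_S$ is the $(j,l)$ block of $U^S$. Hence $V_S$ is an isometry, and on $\rho^{\otimes n}$ its output register is in the state $\Lambda(\rho^{\otimes m})$.

Define $V$ and $V_{-i}$ by (3). The telescoping argument in (10) applies with

$$h_S=\sum_l\langle\Psi\otimes l,\,h(U^S)(\Psi\otimes l)\rangle .$$

The numbers $\langle\Psi\otimes l,U^S(\Psi\otimes l)\rangle$ form a probability vector. Jensen's inequality therefore gives $h_S\le\ln k$. The bound $h(x)\ge-x\ln k$ on $[0,k]$ gives $h_S\ge-\ln k$. Thus

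$$D(V,\rho)\le\frac{H_n-H_m}{L}\le\frac{2\ln k}{L}.\qquad∎$$
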